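# The risk of principal component analysis for an arbitrary spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Gaussian data we determine, up to absolute constants, the mean squared error of the leading $d$-dimensional sample eigenspace and of the $d$-th sample eigenvector. The result holds for every covariance spectrum, every ambient dimension and every $d\le n/2$. No eigengap, effective-rank or relative-rank condition is needed. The upper bounds extend, up to an additive $1/n$, to independent principal scores with ten moments. We also prove that PCA is exactly minimax among rank-$d$ projections, answering a question of Wahl, and we prove a conjecture of Reiß and Wahl on its excess risk.

## 1. Introduction

Let $X=\sum_{k\le p}\sqrt{\lambda_k}\,\zeta_ku_k$ be a centered random vector in $\mathbb R^p$. Its covariance $\Sigma$ has eigenvalues $\lambda_1\ge\dots\ge\lambda_p>0$ and orthonormal eigenvectors $u_k$. From $n$ independent copies form $\hat\Sigma=n^{-1}\sum_s X_sX_s^\top$, with ordered eigenvectors $\hat u_k$. Write
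$$P_d=\sum_{k\le d}u_ku_k^\top,\qquad \hat P_d=\sum_{k\le d}\hat u_k\hat u_k^\top,$$
$$\gamma(x,y)=\frac{xy}{(x-y)^2},\qquad c_{ij}=\frac{\gamma(\lambda_i,\lambda_j)}n\in(0,\infty],\qquad S_{ab}=\sum_{i\le a}\sum_{j>b}c_{ij}.$$
For a fixed Gaussian law with $\lambda_d>\lambda_{d+1}$, classical theory gives $\mathbb E\|\hat P_d-P_d\|_F^2\sim2S_{dd}$ as $n\to\infty$ [5]. We ask for the order of this risk at a given $n$ and a given spectrum, and whether any estimator does better.

### Previous results

*Lower bounds.* Cai, Ma and Wu [3] and Vu and Lei [16] found the minimax rate for spectra with two distinct values. Wahl [18, 19] proved lower bounds for all spectra. The bound in [19] is a maximum over doubly substochastic matrices with entries at most $2c_{ij}$.

*Upper bounds.* Matching upper bounds were known only in restricted regimes.

- Koltchinskii and Lounici [10] require $\|\hat\Sigma-\Sigma\|$ to be small compared with the eigengap.
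- The relative perturbation method of Cardot, Mas and Sarda [4] was developed in [11, 8, 9, 17]. Jirak and Wahl [8] obtain high-probability bounds at the scale $S_{dd}$ when the relative rank
$$\sum_{i\le d}\frac{\lambda_i}{\lambda_i-\lambda_{d+1}}+\sum_{j>d}\frac{\lambda_j}{\lambda_d-\lambda_j}$$
is at most $c\sqrt n$. For $\lambda_j=j^{-\alpha}$ this means $d^2\log^2d\le cn$. The refinements in [8, 17] still require a weighted perturbation norm to be small.
- Dinh, Le and Ho [6] recently obtained matching bounds in probability for the first eigenvector, in a regime left open by Tran and Vu. Their constants depend on the number of eigenvalues above $\lambda_1/2$.

Several of these works allow dependent scores $\zeta_k$, which Theorem 1 below does not.

*Two stated problems.* Wahl [18, §1.3] asks whether PCA is exactly minimax and admissible among rank-$d$ projections; this was known for two-valued spectra. Reiß and Wahl [13, §2.4] conjecture that for $\lambda_j=j^{-\alpha}$ the excess risk is $O(d^{2-\alpha}/n)$ whenever $d^2\log(ed)\le cn$.

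### New results

Define
$$V_d=\min_{0\le a\le d\le b\le p}\big\{(b-a)+S_{ab}\big\},\qquad v_d=\min\Big\{1,\sum_{j\ne d}c_{dj}\Big\}.$$
The *Gaussian orbit model* is the family $N(0,O\Lambda O^\top)^{\otimes n}$, $O\in O(p)$. Here $\Lambda=\operatorname{diag}(\lambda_k)$ is known, and $u_k$ is the $k$-th column of $O$.

**Theorem 1.** Let $n\ge3$ and $1\le d\le\min(p,n/2)$.

(a) If the $\zeta_k$ are independent and $\mathbb E|\zeta_k|^{10}\le M$, then, with $C=C(M)$,
$$\mathbb E\|\hat P_d-P_d\|_F^2\le C(V_d+1/n),\qquad \mathbb E\|\hat u_d\hat u_d^\top-u_du_d^\top\|_F^2\le C(v_d+1/n).$$

(b) If $X$ is Gaussian, then, with an absolute constant $C$,
$$\tfrac19V_d\le\mathbb E\|\hat P_d-P_d\|_F^2\le CV_d,\qquad \tfrac19v_d\le\mathbb E\|\hat u_d\hat u_d^\top-u_du_d^\top\|_F^2\le Cv_d.$$
The lower bounds hold for the maximal risk of every matrix-valued estimator in the orbit model.

The upper bounds are the new part; the lower bounds follow Wahl's argument [19]. Thus his lower bound is sharp for every spectrum. Here are two consequences.

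- For Gaussian triangular arrays with $d\le n/2$, the direction $\hat u_d$ is consistent **if and only if** $\sum_{j\ne d}\lambda_d\lambda_j/(\lambda_d-\lambda_j)^2=o(n)$.
- For $\lambda_j=j^{-\alpha}$ with $\alpha>1$ and $p\ge2d$, taking $d-a=b-d=\lfloor d^2/n\rfloor$ gives
$$V_d\le C_\alpha\frac{d^2}{n}\log\big(e\min(d,n/d)\big).$$
This matches the lower bound in [18, §1.3] for all $d\le n/2$, far beyond the range $d^2\log^2d\le cn$.

**Theorem 2.** In the orbit model, let $d\le n$, $d<p$ and $\lambda_1>\lambda_p$. Among estimators $Q$ with values in the rank-$d$ orthogonal projections, $\hat P_d$ is exactly minimax and admissible. This holds both for the loss $\|Q-P_d\|_F^2$ and for the excess risk $\operatorname{tr}\Sigma(P_d-Q)$.

**Theorem 3.** Let $X$ be a centered Hilbert-valued variable with $\lambda_j=j^{-\alpha}$, $\alpha>1$. Assume $\|\langle X,u\rangle\|_{\psi_2}\le M\|\langle X,u\rangle\|_{L^2}$ for all $u$; the scores may be dependent. There are $c,C>0$, depending only on $\alpha$ and $M$, such that
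$$\mathbb E\operatorname{tr}\Sigma(P_d-\hat P_d)\le Cd^{2-\alpha}/n\qquad\text{for all }d\le cn.$$

This proves the Reiß–Wahl conjecture in a larger range than conjectured.

### Method

Cardot, Mas and Sarda [4] write spectral projectors as contour integrals and measure the perturbation relative to the population resolvent. Coordinate $k$ then carries the weight $\lambda_k/|z-\lambda_k|$. Summing these weights is what produces relative-rank conditions.

We use their idea with two changes. First, we compare the sample resolvent at $z$ with the population resolvent at a shifted point $\omega$, after which only sums of *squared* weights must be controlled. The shift is the Marchenko–Pastur change of variable [14], used in contour integrals by Mestre [12]. Second, we stop the contour short of the real axis and add a boundary correction. This lets it cross the spectrum where there is no gap.

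Throughout, $\|\cdot\|_q$ is the $L^q$ norm. In Sections 2 and 3, $\Sigma$ is diagonal and constants depend only on $M$.

## 2. Spectral projectors above a threshold

Assume the hypothesis of Theorem 1(a) on the scores. By scaling, we place the population threshold at $1$. Put $\chi_k=\mathbf 1\{\lambda_k>1\}$, $D=\sum_k\chi_k$, and
$$w_k(\phi)^2=\frac{\lambda_k}{|e^{\mathrm i\phi}-\lambda_k|^2}=\frac1{\gamma(\lambda_k,1)^{-1}+4\sin^2(\phi/2)},\qquad W(\phi)=\sum_kw_k(\phi)^2.\tag{1}$$
These functions decrease on $[0,\pi]$.

**Proposition 4.** There are constants $\kappa,L,n_0,C>0$ with the following property. Suppose that
$$n\ge n_0,\qquad D\le 3n/4,\qquad L/\sqrt n\le\eta\le1/2,\qquad W(\eta)\le\kappa n.$$
Put $\epsilon_k=\eta^2w_k(\eta)^2+\chi_k/n^2$. Then, for a deterministic $r>0$, the projector $\tilde P=\mathbf 1_{(r,\infty)}(\hat\Sigma)$ satisfies

(a) $\displaystyle\mathbb E|\tilde P_{kk}-\chi_k|\le C\epsilon_k+5\cdot\mathbf 1\{|\lambda_k-1|\ge\eta\}\sum_{l:\,\chi_l\ne\chi_k}c_{kl}$ for every $k$;

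(b) $\mathbb P(\operatorname{tr}\tilde P\ne D)\le C(\eta^2W(0)+1/n)$.

### 2.1 The contour

Assume $\kappa\le1/40$. For $\phi\in[\eta,\pi]$ set
$$\omega=e^{\mathrm i\phi},\qquad t_k=\frac{\lambda_k}{\omega-\lambda_k},\qquad N=N(\omega)=1+\frac1n\sum_kt_k,\qquad z=\omega N.$$
Direct calculation gives
$$|t_k+\chi_k|=\frac{\min(1,\lambda_k)}{|\omega-\lambda_k|}\le\min(w_k,2w_k^2),\qquad \operatorname{Im}t_k=-w_k^2\sin\phi,\qquad|\partial_\phi t_k|=w_k^2.\tag{2}$$
Hence $\sum_k|t_k|^2\le2n$ and $|N-(1-D/n)|\le2\kappa$. Writing $\theta=\arg z$, we obtain
$$\tfrac15\le\operatorname{Re}N\le|z|\le2,\quad 0\le-\arg N\le\frac{5W}{n}\sin\phi,\quad \frac\phi2\le\theta\le\phi,\quad|\partial_\phi\log z|\le2.\tag{3}$$
Let $z_0=re^{\mathrm i\theta_0}$ be the value of $z$ at $\phi=\eta$. This defines $r$.

### 2.2 A relative resolvent estimate

Let $\xi_k\in\mathbb R^n$ contain the $n$ observations of $\zeta_k$. These vectors are independent, and $\mathbb E_k$ denotes integration over $\xi_k$. Define
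$$K=\frac1n\sum_k\lambda_k\xi_k\xi_k^\top,\quad K_k=K-\frac{\lambda_k}n\xi_k\xi_k^\top,\quad R=(z-K)^{-1},\quad R_k=(z-K_k)^{-1},$$
$$q_k=\frac{\xi_k^\top R_k\xi_k}n,\quad U_k=\lambda_kq_k,\quad\delta_k=\omega q_k-1,\quad J_k=z\operatorname{tr}(R-R_k).$$
Finally, put $T=\hat\Sigma(z-\hat\Sigma)^{-1}$ and $e_k=\mathbb ET_{kk}-t_k$.

**Lemma 5.** There are constants $L_0,\kappa,n_0$ such that the hypotheses of Proposition 4, with any $L\ge L_0$, imply
$$\|\delta_k\|_5\le L_0/\sqrt n,\qquad\|J_k\|_5\le C|t_k|\qquad(\eta\le\phi\le\pi),$$
$$\int_\eta^\pi|e_k|\,d\phi+\eta|e_k(\eta)|\le C\epsilon_k.$$
The constant $C$ does not depend on $L$.

*Proof.* **Step 1: identities.** The matrices $K$ and $\hat\Sigma$ have the same nonzero eigenvalues, so $z\operatorname{tr}R=n+\operatorname{tr}T$. Also $T_{kk}=\lambda_k\xi_k^\top R\xi_k/n$. The rank-one inversion formula gives
$$T_{kk}=\frac{U_k}{1-U_k},\qquad J_k=\frac{z\lambda_k\xi_k^\top R_k^2\xi_k}{n(1-U_k)},\qquad 1-U_k=(1-\lambda_k/\omega)(1-t_k\delta_k).\tag{4}$$
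Therefore
$$T_{kk}-t_k=\frac{t_k\delta_k}{1-U_k}=\frac{t_k\delta_k}{1-\lambda_k/\omega}+\frac{(t_k\delta_k)^2}{1-U_k}.\tag{5}$$
With $\bar\delta=\omega\,\mathbb E\operatorname{tr}R/n-1$, we have
$$N\bar\delta=\frac1n\sum_ke_k,\tag{6}$$
$$\delta_k-\bar\delta=\omega\Big(q_k-\frac{\operatorname{tr}R_k}n\Big)-\frac{J_k}{nN}+\frac{\operatorname{tr}T-\mathbb E\operatorname{tr}T}{nN}.\tag{7}$$

**Step 2: fluctuations.** For $x\ge0$,
$$-\operatorname{Im}\frac{e^{\mathrm i\theta/2}}{z-x}=\frac{(|z|+x)\sin(\theta/2)}{|z-x|^2}.$$
Applying this to the spectrum of $K_k$ gives
$$|z|\sin(\theta/2)\,\frac{|R_k\xi_k|^2}n\le-\operatorname{Im}(e^{\mathrm i\theta/2}q_k)\le\phi+|\delta_k|.\tag{8}$$
Taking the imaginary part of $e^{\mathrm i\theta/2}(1-U_k)$, we also get
$$|1-U_k|\ge\sin(\theta/2)\big(1+|z|\lambda_k|R_k\xi_k|^2/n\big).$$
So $|1-U_k|^{-1}$ and $|J_k|$ are both at most $C/\phi$. Moreover,
$$|J_k|\le C|t_k|(1+|\delta_k|/\phi).\tag{9}$$
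If $|t_k\delta_k|\le1/2$, this follows from (4) and (8). Otherwise it follows from $|J_k|\le C/\phi$.

Let $\Delta=\max_k\|\delta_k\|_5$, a continuous function of $\phi$. Applying $\mathbb E_k$ to (8) gives $\|R_k\|_F^2\le Cn(1+\mathbb E_k|\delta_k|/\phi)$. For a matrix $A$ independent of $\xi_k$ we have the standard bound
$$\mathbb E_k|\xi_k^\top A\xi_k-\operatorname{tr}A|^5\le C\|A\|_F^5$$
[1, Lemma B.26]. Together these control the first term of (7).

Now reveal $\xi_1,\dots,\xi_p$ in order. The $k$-th martingale difference of $\operatorname{tr}T$ equals that of $J_k$. By Burkholder's inequality and (9),
$$\|\operatorname{tr}T-\mathbb E\operatorname{tr}T\|_5\le C\Big(\sum_k\|J_k\|_5^2\Big)^{1/2}\le C\sqrt n\,(1+\Delta/\phi).$$
Since $|t_k|\le\sqrt{2n}$, identity (7) yields
$$\|\delta_k-\bar\delta\|_5\le\frac{C_1(1+\Delta/\phi)}{\sqrt n},\qquad|\mathbb E\delta_k-\bar\delta|\le\frac{C|t_k|(1+\Delta/\phi)}n.\tag{10}$$

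**Step 3: the point $\phi=\pi$.** Here $z\le-1/5$. Thus $|q_k|\le5|\xi_k|^2/n$ and $\Delta\le C$. By (5), $T_{kk}-t_k=-h_k\delta_k$ with $0\le h_k\le|t_k|$. Also $\sum_k|t_k|=n(1-N)\le n$. Equation (6) becomes
$$\Big(N+\frac1n\sum_k\mathbb Eh_k\Big)\bar\delta=-\frac1n\sum_k\mathbb E\big[h_k(\delta_k-\bar\delta)\big].$$
With (10), this gives $\Delta(\pi)\le C_2/\sqrt n$. Neither $C_1$ nor $C_2$ depends on $\kappa\le1/40$. Set $L_0=2C_1+C_2+2$.

**Step 4: continuation.** Suppose that $\Delta\le L_0/\sqrt n$ at some $\phi\in[\eta,\pi]$. Then $\Delta\le\phi$.

The coefficient of the linear term in (5) has modulus $w_k^2$. Splitting according to whether $|t_k\delta_k|\le1/2$, the last term in (5) has modulus at most
$$2w_k^2|t_k||\delta_k|^2+C|t_k\delta_k|^5/\phi.$$
Now use (10), $|t_k|\le\chi_k+w_k$, $w_k^2\le n$ and $\phi\ge n^{-1/2}$. This gives
$$|e_k|\le w_k^2|\bar\delta|+C\beta_k,\qquad\beta_k=\frac{w_k^2+w_k^3}n+\frac{\chi_k}{n^2}.\tag{11}$$
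Insert (11) into (6) and absorb the term $\kappa|\bar\delta|$:
$$|\bar\delta|\le\frac Cn\sum_k\beta_k\le C(\kappa n^{-1/2}+n^{-2}).\tag{12}$$
Choose $\kappa$ small and $n_0$ large so that the right side is at most $n^{-1/2}$. Then (10) gives $\Delta\le(2C_1+1)/\sqrt n<L_0/\sqrt n$. By continuity and Step 3, this holds throughout $[\eta,\pi]$. The bound on $J_k$ follows from (9).

Finally, (1) gives $w_k(\phi)^{-2}\ge c(w_k(\eta)^{-2}+\phi^2)$ for $\phi\ge\eta$. Hence
$$\int_\eta^\pi\beta_k\,d\phi+\eta\beta_k(\eta)\le C\big(w_k(\eta)^2/n+\chi_k/n^2\big).$$
By (12), $\int_\eta^\pi|\bar\delta|\,d\phi+\eta|\bar\delta(\eta)|\le C/n$. Substituting both bounds into (11) finishes the proof. ∎

### 2.3 Truncated contour integrals

For smooth functions on $[\eta,\pi]$, define the real-bilinear form
$$\Omega(g,h)=\operatorname{Im}\int_\eta^\pi g\,dh+\operatorname{Re}g(\eta)\operatorname{Im}h(\eta).$$
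For $x\ge0$ and $y$ in the upper half-plane, put
$$f_y(x)=\frac1\pi\Big[\arg(1-x/y)-(\arg y)\operatorname{Re}\frac x{y-x}\Big].$$
Since $d\log(1-x/z)=\frac x{z-x}\,d\log z$, we have
$$\Omega\Big(\frac x{z-x},\log z\Big)=-\pi f_{z_0}(x),\qquad\Omega(t_k,\mathrm i\phi)=-\pi f_{e^{\mathrm i\eta}}(\lambda_k).\tag{13}$$

**Lemma 6.** If $\vartheta=\arg y\in(0,1/2]$, then
$$|f_y(x)-\mathbf 1\{x>|y|\}|\le C\vartheta^2\frac{x|y|}{|y-x|^2}\le-C'\vartheta\operatorname{Im}\frac x{y-x}.$$

*Proof.* Scale to $|y|=1$. If $|x-1|<\vartheta$, then $f_y(x)$ is bounded and $\vartheta^2x/|y-x|^2\ge1/8$.

Otherwise, $f_{e^{\mathrm is}}(x)\to\mathbf 1\{x>1\}$ as $s\downarrow0$, and
$$\pi\,\partial_sf_{e^{\mathrm is}}(x)=-s\,\partial_s\operatorname{Re}\frac x{e^{\mathrm is}-x}.$$
For $s\le\vartheta$ the right side has modulus at most $4sx/|y-x|^2$. Integrate over $s$. ∎

Write $g_x=1/(\omega-x)$ and $\rho_x=|e^{\mathrm i\eta}-x|$. Call $x,s$ *separated* if one is at least $1+\eta$ and the other is at most $1-\eta$.

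**Lemma 7.** For $x,s\ge-1/2$,
$$|\Omega(g_x,g_s)|\le\frac{C\eta^2}{\rho_x^2\rho_s^2}+\frac{\pi\,\mathbf 1\{x,s\text{ separated}\}}{(x-s)^2}.$$

*Proof.* Suppose first that $|x-1|\ge\eta$ and $|s-1|\ge\eta$. By residues, $\operatorname{Im}\int_0^\pi g_x\,dg_s=\frac1{2\mathrm i}\oint g_x\,dg_s$ has modulus $\pi/(x-s)^2$ if $x,s$ are separated, and vanishes otherwise. It differs from $\Omega(g_x,g_s)$ by
$$\operatorname{Im}\int_0^\eta\big(g_x-\operatorname{Re}g_x(\eta)\big)\,dg_s.$$
On $[0,\eta]$ we have $|g_x'|\le C/\rho_x^2$ and $|g_s'|\le C/\rho_s^2$, and $g_x(0)$ is real. This gives the claim.

For the remaining case, integration by parts gives
$$\Omega(g_x,g_s)=\int_\eta^\pi\big(\operatorname{Im}g_x\,d\operatorname{Re}g_s-\operatorname{Im}g_s\,d\operatorname{Re}g_x\big),$$
where
$$\operatorname{Im}g_x=-\frac{\sin\phi}{|\omega-x|^2},\qquad\partial_\phi\operatorname{Re}g_x=-\frac{(1-x^2)\sin\phi}{|\omega-x|^4}.$$
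By antisymmetry we may assume $|s-1|<\eta$. On $[\eta,\pi]$ we have $|\omega-s|\ge c\phi$ and $|\omega-x|\ge c\rho_x$. Therefore
$$|\Omega(g_x,g_s)|\le\frac C{\rho_x^2}\int_\eta^\pi\Big(\frac\eta{\phi^2}+\frac{|1-x^2|}{|\omega-x|^2}\Big)d\phi\le\frac C{\rho_x^2},$$
because the second summand is a Poisson kernel. Since $\rho_s\le2\eta$, the claim follows. ∎

We also use a classical identity of Boole's type. Let $H(y)=1+\sum_jm_j/(y-x_j)$ be a finite sum with $m_j>0$ and distinct real $x_j$. Its zeros $\tau_j<x_j$ are real and interlace its poles. Thus $H(y)=\prod_j\frac{y-\tau_j}{y-x_j}$, and on the real line $\{H<0\}=\bigcup_j(\tau_j,x_j)$. Consequently,
$$\log H(y)=\int_{\{H<0\}}\frac{ds}{y-s},\qquad\int_{\{H<0\}}\frac{ds}{(x-s)^2}=-\frac{H'(x)}{H(x)}.\tag{14}$$
Here $y$ and $x$ lie outside the closure of $\{H<0\}$.

### 2.4 Proof of Proposition 4(a)

Write $f=f_{z_0}$. By Lemma 6, Lemma 5 and (2),
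$$\mathbb E|f(\hat\Sigma)_{kk}-\tilde P_{kk}|\le-C\eta\operatorname{Im}\mathbb ET_{kk}(\eta)\le C\epsilon_k.\tag{15}$$
By (13), $f(\hat\Sigma)_{kk}=-\pi^{-1}\Omega(T_{kk},\log z)$. Lemma 5 and (3) allow us to replace $\mathbb ET_{kk}$ by $t_k$ at cost $C\epsilon_k$. Since $\log z=\mathrm i\phi+\log N$, another use of (13) and Lemma 6 gives
$$\mathbb Ef(\hat\Sigma)_{kk}=\chi_k-\pi^{-1}\Omega(t_k,\log N)+O(\epsilon_k).\tag{16}$$

Let $F=\{s\in\mathbb R:N(s)<0\}$. If $\lambda_k\le1$, then $\lambda_k\le4w_k(\eta)^2$. So for $s\le-1/2$ we have $N(s)\ge1-D/n-8\kappa>0$, and hence $F\subset(-1/2,\infty)$. By (14) and (3),
$$\log N=\int_Fg_s\,ds,\qquad\int_F\frac{ds}{\rho_s^2}=\frac{-\arg N(e^{\mathrm i\eta})}{\sin\eta}\le1.$$
As $t_k=\lambda_kg_{\lambda_k}$, Lemma 7 gives
$$\pi^{-1}|\Omega(t_k,\log N)|\le C\epsilon_k+\int_F\frac{\lambda_k\,\mathbf 1\{\lambda_k,s\text{ separated}\}}{(\lambda_k-s)^2}\,ds.\tag{17}$$
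The last integral vanishes if $|\lambda_k-1|<\eta$. To bound it otherwise, split $N=N_++N_-$, where
$$N_+(s)=1+\frac1n\sum_{\lambda_i>1}\frac{\lambda_i}{s-\lambda_i},\qquad N_-(s)=\frac1n\sum_{\lambda_j\le1}\frac{\lambda_j}{s-\lambda_j}.$$
For $s\le1-\eta$ and $\lambda_i>1$, we have $s/(\lambda_i-s)\le1/\rho_{\lambda_i}\le2w_i(\eta)^2$. Therefore $N_+(s)\ge1-D/n-2\kappa\ge1/5$ for all $s\le1-\eta$.

If $\lambda_k\ge1+\eta$, the integration in (17) is thus over a subset of $\{1+5N_-<0\}$. By (14), the integral is at most
$$\frac{-5\lambda_kN_-'(\lambda_k)}{1+5N_-(\lambda_k)}\le5\sum_{\lambda_j\le1}c_{kj}.$$
If $\lambda_k\le1-\eta$, the integration is over a subset of $\{N_+<0\}$, because $N_-\ge0$ on $(1,\infty)$. The integral is then at most
$$\frac{-\lambda_kN_+'(\lambda_k)}{N_+(\lambda_k)}\le5\sum_{\lambda_i>1}c_{ki}.$$
Finally, $\tilde P_{kk}-\chi_k$ has constant sign, so (15)–(17) prove (a). ∎

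### 2.5 Proof of Proposition 4(b)

Put $\epsilon=\eta^2W(0)+1/n$. We may assume $\epsilon\le1$. Note that $\sum_k\epsilon_k\le\epsilon$.

With $N_0=N(e^{\mathrm i\eta})$, explicit integration gives
$$\sum_k\Omega(t_k,\log N)=n\,\Omega(N-1,\log N)=n\big(\operatorname{Re}N_0\arg N_0-\operatorname{Im}N_0\big).$$
This is $O(n|\arg N_0|^3)=O(\epsilon)$ by (3). Summing (15) and (16), we get
$$\mathbb E|\operatorname{tr}\tilde P-\operatorname{tr}f(\hat\Sigma)|+|\mathbb E\operatorname{tr}f(\hat\Sigma)-D|\le C\epsilon.$$
Since $\operatorname{tr}\tilde P$ is an integer, the Markov and Chebyshev inequalities reduce (b) to showing $\operatorname{Var}\operatorname{tr}f(\hat\Sigma)\le C\epsilon$. From now on $\phi=\eta$.

Let $\sigma_k(x)$ be the number of eigenvalues of $K$ above $x$, minus the same number for $K_k$. By interlacing, $\sigma_k\in\{0,1\}$. Set
$$\ell(x)=\frac{\operatorname{Im}z_0}{|z_0-x|^2},\qquad\nu_k=\int_0^\infty|\sigma_k-\chi_k|\,\ell\,dx,\qquad\mathcal A=\sum_k\mathbb E\nu_k^2.$$
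Suppose $g(0)=0$ and $|g'|\le C\ell$. Then $\operatorname{tr}g(K)-\operatorname{tr}g(K_k)=\int_0^\infty g'\sigma_k$ is within $C\nu_k$ of a constant. The Efron–Stein inequality gives $\operatorname{Var}\operatorname{tr}g(\hat\Sigma)\le C\mathcal A$.

This applies to $g=f$ and to $g(x)=\eta\operatorname{Im}\frac x{z_0-x}$. Also, $\eta|\mathbb E\operatorname{Im}\operatorname{tr}T|\le C\epsilon$ by (15). Hence
$$\operatorname{Var}\operatorname{tr}f(\hat\Sigma)\le C\mathcal A,\qquad\mathcal B:=\mathbb E(\operatorname{Im}\operatorname{tr}T)^2\le C(\mathcal A+\epsilon^2)/\eta^2.\tag{18}$$

We have $\ell(x)=\partial_x\arg(1-x/z_0)$ and $\det(z_0-K)/\det(z_0-K_k)=1-U_k$. So $\int_0^\infty\sigma_k\ell=\arg(1-U_k)$, while $\int_0^\infty\ell=\pi-\theta_0$. Thus
$$\nu_k=\begin{cases}\arg(1-U_k),&\chi_k=0,\\ |\arg(z_0(U_k-1))|\le|\arg(U_k-1)|,&\chi_k=1.\end{cases}$$

*Case $\lambda_k\le2$.* Use $|\arg(1+y)|\le\pi|y|$ and $|1-q_k|\le\eta+|\delta_k|$ to get
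$$\nu_k\le\Big|\arg\frac{1-U_k}{1-\lambda_k}\Big|\le\frac{\pi\lambda_k(\eta+|\delta_k|)}{|1-\lambda_k|}.$$
By Lemma 5, $\mathbb E\nu_k^2\le C\eta^2\gamma(\lambda_k,1)$.

*Case $\lambda_k>2$.* The event $|\delta_k|>1/4$ has probability at most $Cn^{-5/2}$. Outside it, the number
$$z_0q_k-z_0/\lambda_k=N_0(1+\delta_k-\omega/\lambda_k)$$
has real part at least $c$. Indeed, the second factor is within $3/4$ of $1$, and $|\arg N_0|\le1/8$. Therefore $\nu_k\le C(|\operatorname{Im}(z_0q_k)|+\eta/\lambda_k)$ outside that event.

The matrix $\operatorname{Im}(z_0R_k)$ is negative semidefinite, with trace $\operatorname{Im}(\operatorname{tr}T-J_k)$. For semidefinite $A$ we have $\mathbb E_k(\xi_k^\top A\xi_k)^2\le C(\operatorname{tr}A)^2$. Since $\|J_k\|_2\le C$ in this case,
$$\mathbb E\nu_k^2\le C(\mathcal B+1)/n^2+C\eta^2\gamma(\lambda_k,1).$$

There are at most $n$ indices in the second case. Summing over $k$ and using (18) gives
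$$\mathcal A\le C\epsilon+C\mathcal B/n\le C\epsilon+C\mathcal A/L^2.$$
The constants do not depend on $L\ge L_0$. Fix $L$ large enough to absorb the last term. Then $\mathcal A\le C\epsilon$, which proves (b). ∎

## 3. Proof of Theorem 1

In part (a) we may assume that $n$ exceeds any fixed constant, since otherwise the term $C/n$ covers the loss.

### 3.1 Subspaces

Fix a small constant $\kappa_0\le1/4$. Let $(a,b)$ minimize $\kappa_0(b-a)+S_{ab}$ over $0\le a\le d\le b\le p$, and put $m=b-a$ and $S=S_{ab}$. Since $\kappa_0m+S\le V_d$, it suffices to bound the risk by $C(m+S+1/n)$.

The loss is at most $2\min(d,p-d)$. So we may assume $a\ge1$, $b<p$ and $m\le c_1n$, where $c_1\le1/4$ is a small constant. As $S$ is finite, $\lambda_a>\lambda_{b+1}$. Comparing $(a,b)$ with $(a-1,b)$ and $(a,b+1)$ gives
$$\sum_{j>b}c_{aj}\le\min(\kappa_0,S),\qquad\sum_{i\le a}c_{i,b+1}\le\min(\kappa_0,S).\tag{19}$$

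**Choice of threshold.** Let $G(\mu)=\sum_{k\notin(a,b]}\gamma(\lambda_k,\mu)$. We claim that
$$G_*:=\min_{\lambda_{b+1}<\mu<\lambda_a}G(\mu)\le C\min(\sqrt{\kappa_0}\,n,\ nS+1).\tag{20}$$
If $\lambda_a\le4\lambda_{b+1}$, take the midpoint $\mu$. Then $\gamma(\lambda_i,\mu)\le16nc_{i,b+1}$ for $i\le a$, and $\gamma(\lambda_j,\mu)\le4nc_{aj}$ for $j>b$. Now apply (19).

Otherwise put $h=\sum_{i\le a}\lambda_i^{-1}$ and $\tau=\sum_{j>b}\lambda_j$. Since $\gamma(x,y)\ge y/x$ for $x>y$,
$$h\tau\le nS,\qquad h\lambda_{b+1}\le n\kappa_0,\qquad\tau/\lambda_a\le n\min(\kappa_0,S).$$
Also $h\lambda_a\le n$. On $[2\lambda_{b+1},\lambda_a/2]$ we have $G(\mu)\le4(\mu h+\tau/\mu)$. The choice $\mu=\max(2\lambda_{b+1},\sqrt{\kappa_0}\lambda_a)$ gives the first bound in (20). The choice $\mu=\min(2\tau,\lambda_a/2)$ gives the second.

**Application of Proposition 4.** Scale so that the minimizing $\mu$ is $1$. Then $a\le D\le b\le3n/4$. Choose $\kappa_0$ so that $G_*\le\kappa n/2$, and set
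$$\eta^2=\max(L^2,4/\kappa)\,\frac{m+1}n.$$
For small $c_1$ and large $n$, we have $\eta\le1/2$. By (1) and (20),
$$W(\eta)\le G_*+2m/\eta^2\le\kappa n,\qquad\eta^2W(\eta)\le C(m+S+1/n).$$

Sum Proposition 4(a) over $k$. In the resulting double sum of the $c_{kl}$, pairs with both indices outside $(a,b]$ contribute at most $2S$. For every pair that occurs, $\lambda_k$ and $\lambda_l$ lie on opposite sides of $1$, and $|\lambda_k-1|\ge\eta$. So
$$\gamma(\lambda_k,\lambda_l)^{-1}\ge\max\{\gamma(\lambda_k,1)^{-1},\ \gamma(\lambda_l,1)^{-1},\ \eta^2/2\}.$$
By (1), this implies $c_{kl}\le3\min(w_k(\eta)^2,w_l(\eta)^2)/n$. Hence the pairs with an index in $(a,b]$ contribute at most $6\kappa m$. We conclude that
$$\mathbb E\|\tilde P-P_D\|_F^2=\sum_k\mathbb E|\tilde P_{kk}-\chi_k|\le C(m+S+1/n).$$

Next, $\|P_D-P_d\|_F^2\le m$. The projectors $\hat P_d$ and $\tilde P$ are nested, so
$$\|\hat P_d-\tilde P\|_F^2=|\operatorname{tr}(\tilde P-P_d)|\le\sum_k|(\tilde P-P_d)_{kk}|=\|\tilde P-P_d\|_F^2.$$
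The triangle inequality gives the first bound in (a).

### 3.2 Individual eigenvectors

We may assume that $v_d$ is below a small constant. With the conventions $\lambda_0=\infty$ and $\lambda_{p+1}=0$, define
$$\mu_-=\tfrac12(\lambda_d+\lambda_{d+1}),\qquad\mu_+^{-1}=\tfrac12(\lambda_d^{-1}+\lambda_{d-1}^{-1}).$$
Then $\gamma(\lambda_k,\mu_-)\le4nc_{dk}$ for $k\ne d$, and $\gamma(\lambda_d,\mu_-)\le16+8nv_d$. The same bounds hold for $\mu_+$, since $\gamma(1/x,1/y)=\gamma(x,y)$.

At both thresholds, therefore, $W(0)\le C(1+nv_d)\le\kappa n$. Apply Proposition 4 at each with $\eta=L/\sqrt n$, obtaining projectors $\tilde P^-$ and $\tilde P^+$. By Proposition 4(b), they equal $\hat P_d$ and $\hat P_{d-1}$ outside an event of probability at most $C(v_d+1/n)$. When they do,
$$\tfrac12\|\hat u_d\hat u_d^\top-u_du_d^\top\|_F^2=(1-\tilde P^-_{dd})+\tilde P^+_{dd}.$$
By Proposition 4(a), the right side has mean at most $C(v_d+1/n)$. This completes the proof of Theorem 1(a).

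### 3.3 Removing $1/n$ for Gaussian data

Let $s_d=\sum_{i\le d}\lambda_i^{-1}\sum_{j>d}\lambda_j$. We show that, for an absolute constant $c_0>0$,
$$s_d\le c_0\quad\Longrightarrow\quad\mathbb E\|\hat P_d-P_d\|_F^2\le Cs_d/n.\tag{21}$$
Partition $\hat\Sigma$ after coordinate $d$. Put $\Gamma=\hat\Sigma_{11}^{-1}\hat\Sigma_{12}$ and $Z=\operatorname{tr}\hat\Sigma_{11}^{-1}\operatorname{tr}\hat\Sigma_{22}$.

For $k>d$ write $\hat u_k=(x_k,y_k)$. Its eigenvalue satisfies $\hat\lambda_k\le\|\hat\Sigma_{22}\|$ by interlacing, and $(I-\hat\lambda_k\hat\Sigma_{11}^{-1})x_k=-\Gamma y_k$. On $\{Z\le1/2\}$ it follows that
$$\|\hat P_d-P_d\|_F^2=2\sum_{k>d}|x_k|^2\le8\|\Gamma\|_F^2.$$
The diagonal entry $(\hat\Sigma_{11}^{-1})_{ii}$ has the law of $n/(\lambda_i\chi^2_{n-d+1})$. By independence of the two blocks of coordinates,
$$\mathbb E\|\Gamma\|_F^2=\frac{s_d}{n-d-1}\le\frac{4s_d}n.$$
Let $q=\lceil n/8\rceil$. The chi-square moment formulas give $\|n/\chi^2_{n-d+1}\|_q\le n/(n-d+1-2q)\le8$ and $\|\chi_n^2/n\|_q\le2$. By Minkowski's inequality and independence, $\|Z\|_q\le16s_d$. For $s_d\le1/64$ we get
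$$2d\,\mathbb P(Z>1/2)\le n(32s_d)^q\le Cs_d/n.$$
This proves (21).

If $nV_d\ge c_0$, part (a) already gives the upper bound in (b). Otherwise $V_d=S_{dd}$ and $s_d\le nV_d$, so (21) applies.

Similarly, part (a) suffices if $nv_d\ge c_0/2$. Otherwise $\sum_{i<d}\lambda_d/\lambda_i$ and $\sum_{j>d}\lambda_j/\lambda_d$ are both at most $nv_d$. Hence $s_d,s_{d-1}\le2nv_d$. Apply (21) to both terms of $\hat u_d\hat u_d^\top=\hat P_d-\hat P_{d-1}$.

### 3.4 Lower bounds

We use the equivariant Cramér–Rao argument of [19]. Consider estimating $\sum_{k\in I}u_ku_k^\top$ for an index set $I$. Projecting an estimator onto a Frobenius ball and averaging over $O(p)$ does not increase its maximal risk. So let $Q$ be bounded and equivariant.

Invariance under sign changes gives $\mathbb E_OQ=O\operatorname{diag}(m_k)O^\top$ for some numbers $m_k$. Differentiate at the identity along rotations in the $(i,j)$ plane. The score is $\pm n(\lambda_j^{-1}-\lambda_i^{-1})\hat\Sigma_{ij}$, which has variance $1/c_{ij}$. By Cauchy–Schwarz,
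$$(m_i-m_j)^2\le\mathbb EQ_{ij}^2/c_{ij}.$$
Let $A=\{i\in I:m_i\ge2/3\}$ and $B=\{j\notin I:m_j\le1/3\}$. Counting the diagonal entries and the entries in $A\times B$, the risk is at least
$$\frac19\Big(|I\setminus A|+|I^c\setminus B|+\sum_{i\in A,\,j\in B}c_{ij}\Big).$$
For $I=\{d\}$ this is at least $v_d/9$. For $I=\{1,\dots,d\}$, put $a=|A|$ and $b=p-|B|$. Since $\gamma(x,y)$ decreases in $x/y>1$, the double sum is at least $S_{ab}$. The risk is therefore at least $V_d/9$. ∎

## 4. Exact minimaxity

The main step is a monotonicity property of spherical integrals.

**Lemma 8.** Let $A$ and $G$ be diagonal matrices with nonincreasing entries. For symmetric $B$, put
$$\Psi(B)=\int_{O(p)}OGO^\top\exp\big(\operatorname{tr}(BOAO^\top)\big)\,dO.$$
If $B$ is diagonal with nonincreasing entries, then so is $\Psi(B)$.

*Proof.* Let $\mathcal W=\{b\in\mathbb R^p:b_1>\dots>b_p\}$, and let $\varphi\ge0$ be continuous with compact support in $\mathcal W$. On symmetric matrices define
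$$M_0(O\operatorname{diag}(b)O^\top)=\varphi(b)\,OGO^\top\qquad(b\in\mathcal W),$$
extended by zero. Let $M_t$ be the bounded solution of the heat equation with this initial value, for the Laplacian of the Frobenius metric. It is equivariant under conjugation. In particular, $M_t(\operatorname{diag}b)=\operatorname{diag}(\psi_k(t,b))$.

Perturb $\operatorname{diag}b$ by $s/\sqrt2$ in the entries $(k,l)$ and $(l,k)$. To second order, $b_k$ and $b_l$ move by $\pm s^2/(2(b_k-b_l))$, and their eigenvectors rotate through the angle $s/(\sqrt2(b_k-b_l))$. Summing the second derivatives gives, on $\mathcal W$,
$$\partial_t\psi_k=\mathcal L\psi_k+\sum_{j\ne k}r_{kj}(\psi_j-\psi_k),\qquad r_{kj}=(b_k-b_j)^{-2},\tag{22}$$
where
$$\mathcal L=\sum_i\partial_i^2+\sum_{i<j}\frac{\partial_i-\partial_j}{b_i-b_j}.$$
The jump term in (22) is the one-particle eigenvector moment flow of [2].

The Vandermonde product $\mathcal V=\prod_{i<j}(b_i-b_j)$ is harmonic, and $\mathcal L=\mathcal V^{-1}\nabla\cdot\mathcal V\nabla$. Hence $\mathcal L\log\mathcal V=0$. Also $\mathcal L|b|^2=p(p+1)$. For a large constant $C_p$, the function
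$$\Phi=|b|^2-\log\mathcal V+C_p+(p(p+1)+1)t$$
is positive. It has compact sublevel sets in $[0,1/2]\times\mathcal W$, and $(\partial_t-\mathcal L)\Phi=1$.

Suppose $\psi_l>\psi_k$ somewhere in $[0,1/2]\times\mathcal W$, for some $k<l$. For small $\varepsilon>0$, the function $\psi_l-\psi_k-\varepsilon\Phi$ then attains a positive maximum over $t$, $b$ and $k<l$. The initial values are ordered, so $t>0$ at the maximum. Applying $\partial_t-\mathcal L$ there gives
$$\sum_{j\ne l}r_{lj}(\psi_j-\psi_l)-\sum_{j\ne k}r_{kj}(\psi_j-\psi_k)\ge\varepsilon.\tag{23}$$
By maximality, $\psi_j\le\psi_l$ for $j\ge k$, and $\psi_j\ge\psi_k$ for $j\le l$. Consider the contribution of each index $j$ to (23).

- If $k\le j\le l$, the contribution is clearly nonpositive.
- If $j<k$, then $r_{lj}\le r_{kj}$, so $r_{lj}(\psi_j-\psi_l)\le r_{lj}(\psi_j-\psi_k)\le r_{kj}(\psi_j-\psi_k)$.
- If $j>l$, then $r_{lj}\ge r_{kj}$, so $r_{lj}(\psi_j-\psi_l)\le r_{kj}(\psi_j-\psi_l)\le r_{kj}(\psi_j-\psi_k)$.

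Every contribution is nonpositive, which contradicts (23). Hence the $\psi_k$ stay ordered.

Finally, $M_{1/2}(B)$ is a positive multiple of $\int M_0(H)\,e^{-\|H\|_F^2/2+\operatorname{tr}(BH)}\,dH$. Let $\varphi$ concentrate at a point of $\mathcal W$, and normalize. This proves the lemma when $A$ and $B$ have distinct entries. Continuity gives the general case. ∎

**Proof of Theorem 2.** Each loss is a constant minus a positive multiple of $\operatorname{tr}(QOGO^\top)$. For the Frobenius loss, $G$ is the diagonal projector on the first $d$ coordinates. For the excess risk, $G=\Lambda$.

Give $O$ the Haar prior, and put $A=-\frac n2\Lambda^{-1}$, whose entries are nonincreasing. The posterior mean of $OGO^\top$ is a positive multiple of $\Psi(\hat\Sigma)$. By equivariance and Lemma 8, its eigenvectors in nonincreasing order of eigenvalue are $\hat u_1,\dots,\hat u_p$. By Ky Fan's principle, $\hat P_d$ is a Bayes rule. Its risk is constant in $O$, so it is minimax.

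For admissibility we show that the Bayes rule is almost surely unique. Let $A_0$ and $G_0$ be the traceless parts of $A$ and $G$. Both matrices are nonscalar and similarly ordered, so $\operatorname{tr}(A_0G_0)>0$. Schur orthogonality on traceless symmetric matrices gives
$$\Psi(\operatorname{diag}b)_{dd}-\Psi(\operatorname{diag}b)_{d+1,d+1}=\frac{\operatorname{tr}(A_0G_0)}{p(p+1)/2-1}\,(b_d-b_{d+1})+O(|b|^2).$$
Because $d\le\min(n,p)$, this analytic function is not identically zero on the subspace where $b_j=0$ for $j>\min(n,p)$. The nonzero sample eigenvalues have a joint density. So the $d$-th eigengap of $\Psi(\hat\Sigma)$ is almost surely positive, and the Bayes rule is unique.

An estimator whose risk is nowhere larger is also Bayes. Since the laws in the model are mutually absolutely continuous, it equals $\hat P_d$ almost surely under each of them. ∎

**The restriction to projections is necessary.** The posterior mean of $P_d$ is equivariant and is not a projection. It therefore has strictly smaller constant Frobenius risk.

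**Hilbert spaces.** Theorem 1(b) and the minimaxity under Frobenius loss also hold for an infinite summable spectrum, which is the setting of [18]. The $n$ nonzero sample eigenvalues are almost surely simple. Hence the risk of PCA computed from the first $p$ coordinates converges to the full risk as $p\to\infty$. The quantities $v_d$ and $V_d$ converge too, since only $b\le2d$ matters in $V_d$. Finally, the prior that rotates only the first $p$ coordinates has the $p$-dimensional Bayes risk. Letting $p\to\infty$ proves both claims.

## 5. Proof of Theorem 3

Here we measure $\Xi=\hat\Sigma-\Sigma$ relative to the distances $x_k=|\lambda_k-\mu|$, where $\mu=(\lambda_d+\lambda_{d+1})/2$. The block splitting below is in the spirit of [7].

Put $Q=\hat P_d-P_d$ and $\mathcal E=-\operatorname{tr}\Sigma Q$. In the population eigenbasis, $(Q^2)_{kk}=|Q_{kk}|$ and $\operatorname{tr}Q=0$. Also $\operatorname{tr}\hat\Sigma Q\ge0$. As in [13], it follows that
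$$\mathcal E=\sum_kx_k|Q_{kk}|=\frac12\sum_{k,l}(x_k+x_l)Q_{kl}^2,\qquad\mathcal E\le\operatorname{tr}\Xi Q.$$

Let $I=\{k:\lambda_k\ge2\mu\}$. It contains every $k\le d/2$ and no $k>d$. For $d\le cn$, the standard sub-Gaussian covariance bound [15, Theorem 4.6.1] gives
$$\|\Sigma_{II}^{-1/2}\Xi_{II}\Sigma_{II}^{-1/2}\|\le1/4$$
with probability at least $1-2e^{-cn}$. The block $Q_{II}$ is negative semidefinite, so on this event
$$\operatorname{tr}\Xi_{II}Q_{II}\le\frac14\sum_{k\in I}\lambda_k|Q_{kk}|\le\mathcal E/2.$$
Applying Cauchy–Schwarz to the remaining entries gives
$$\mathcal E\le8\sum_{(k,l)\notin I^2}\frac{\Xi_{kl}^2}{x_k+x_l}.$$

Since $\mathbb E\Xi_{kl}^2\le C\lambda_k\lambda_l/n$, it remains to sum $\lambda_k\lambda_l/(x_k+x_l)$ over $(k,l)\notin I^2$.

For $k\in(d/2,2d]$ we have $x_k\ge cd^{-\alpha-1}(1+|k-d|)$. The pairs with both indices in this range therefore contribute at most
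$$Cd^{1-\alpha}\sum_{k,l\le2d}\frac1{1+|k-d|+|l-d|}\le Cd^{2-\alpha}.$$
For any other pair, $x_k+x_l\ge c\mu$, and hence $x_k+x_l\ge c(\mu+\lambda_k)$. By symmetry we may assume $l\notin I$, so that $l>d/2$. These pairs contribute at most
$$C\sum_k\frac{\lambda_k}{\mu+\lambda_k}\sum_{l>d/2}\lambda_l\le Cd^{2-\alpha}.$$
On the exceptional event, $\mathcal E\le\operatorname{tr}\Sigma$. This contributes at most $Ce^{-cn}\le Cd^{2-\alpha}/n$ to the expectation. ∎
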